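\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}
\begin{document}
\title[Automorphisms of Stein surfaces]{A topological finiteness theorem for automorphisms of Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
If the intersection form of a Stein surface has three positive directions,
then its automorphism group acts properly discontinuously. If in addition
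$b_2$ is finite, the surface has only finitely many injective holomorphic
self-maps, all of them surjective. In particular, the oriented topological
type of a Stein surface can rule out tame discrete subsets.
\end{abstract}
\maketitle

\section{Introduction}

Tame discrete subsets of $\C^n$ were introduced by Rosay and Rudin \cite{RR}.
Winkelmann \cite{W1} carried the notion over to all complex manifolds.

\begin{definition}
An infinite closed discrete subset $D$ of a complex manifold $X$ is {\em tame}
if, given an exhaustion function $\rho$ on $X$ and positive numbers
$\zeta(x)$, $x\in D$, some automorphism $\phi$ satisfies $\rho\circ\phi\ge\zeta$
on $D$.
\end{definition}

Tame sets behave as in $\C^n$ on character-free linear algebraic groups of
dimension at least two and on many homogeneous spaces \cite{W1,W2,Dv}; see also
\cite{AU}. On the other hand, they do not exist if the group $\Aut(X)$ of
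holomorphic automorphisms is a Lie group with countably many components
\cite[\S4]{W1}. This leads to a basic question: which Stein manifolds can have
a large automorphism group?

The usual reasons for $\Aut(X)$ to be small are Kobayashi hyperbolicity or a
compactification of logarithmic general type \cite{Sa}. Both depend on the
complex structure near infinity. The results of Bedford \cite{Be} and Mok
\cite{Mo} use the middle homology of a Stein manifold, but in combination with
hyperbolicity. We show that in dimension two the topology of a compact subset
can suffice.

All manifolds are connected unless stated otherwise, and a Stein surface is a
Stein manifold of dimension two.

\begin{definition}
For a complex surface $X$, let $b^+(X)\in\{0,1,\ldots,\infty\}$ be the supremum
of the dimensions of the subspaces of $H_2(X,\R)$ on which the intersection
form is positive definite.
\end{definition}

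\begin{theorem}\label{main}
Let $X$ be a Stein surface with $b^+(X)\ge3$.
\begin{enumerate}
\item $\Aut(X)$ is a countable discrete group which acts properly
discontinuously on $X$.
\item If $b^+(X)<\infty$, then $\Aut(X)$ is finite.
\item If $b_2(X)<\infty$, then every injective holomorphic map $X\to X$ is an
automorphism.
\end{enumerate}
\end{theorem}

There is no assumption of algebraicity, growth, curvature or hyperbolicity.
For instance, the affine quintic $Q=\{x^5+y^5+z^5=1\}$ is simply connected, with
$b^+=8$ and $b_2=64$. So {\em every} Stein structure on the oriented
topological manifold $Q$ has a finite automorphism group. Moreover $(i)$ holds
for every Stein surface into which $Q$ admits an orientation preserving
topological embedding, since open embeddings preserve intersection numbers.

\begin{corollary}\label{no-tame}
A Stein surface with $b^+\ge3$ contains no tame discrete subset.
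\end{corollary}

Domains in $\C^2$ have $b^+=0$, but their coverings need not. This gives a
result on transcendental curves whose main hypothesis concerns a single ball.

\begin{theorem}\label{curves}
Let $C\subset\C^2$ be an irreducible closed analytic curve. Suppose that for
some open ball $U$ the curve $C\cap U$ is irreducible and its regular part has
positive genus. Then $\Aut(\C^2\setminus C)$ acts properly discontinuously, and
$\C^2\setminus C$ contains no tame discrete subset.
\end{theorem}

We expect that $b^+\ge1$ is enough in theorem~\ref{main}. We have not been able
to prove this, and the cases $b^+=1,2$ are left open.

The proof has three steps. Positive homology classes produce square-integrable
holomorphic $2$-forms (\S\ref{s-hodge}). Two such forms produce integrable
pluricanonical forms which give local coordinates (\S\ref{s-coord}). These
force the action to be proper (\S\ref{s-proper}), and a cycle of positive
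self-intersection cannot be moved off itself. Several tools are borrowed.
Representing compactly supported classes by $L^2$ harmonic forms is standard,
see Anderson \cite{An}, and Gromov \cite{Gr} used $L^2$ Hodge theory to obtain
holomorphic forms on coverings of compact K\"ahler manifolds. The passage from
$L^2$ to $L^p$ extension by iteration is due to Berndtsson and P\u aun
\cite{BP}. The invariant density in \S\ref{s-proper} is that of Narasimhan and
Simha \cite{NS}, and the use of a Bergman type metric follows Kobayashi
\cite{Ko}.

\section{Comparison between Riemann surfaces and Stein surfaces}

The intersection form of an open Riemann surface $Y$ is non-zero exactly when
$Y$ has positive genus. In this case the following facts are classical:
\begin{enumerate}
\item $Y$ carries a non-zero square-integrable holomorphic $1$-form.
\item $\Aut(Y)$ acts properly discontinuously.
\item If the genus is finite, then so is $\Aut(Y)$.
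\end{enumerate}
Here $(ii)$ and $(iii)$, the open versions of Schwarz's finiteness theorem,
come from uniformization. For Stein surfaces no uniformization is available.
Nevertheless:
\begin{enumerate}
\item If $b^+(X)\ge1$, then $X$ carries a non-zero square-integrable
holomorphic $2$-form (proposition~\ref{hodge}).
\item If $b^+(X)\ge3$, then $\Aut(X)$ acts properly discontinuously.
\item If $3\le b^+(X)<\infty$, then $\Aut(X)$ is finite.
\end{enumerate}

\section{Results for other manifolds}

The following examples explain the hypotheses of theorem~\ref{main}.
\begin{enumerate}
\item {\em The sign matters.} If $p$ is a polynomial with $d\ge2$ roots, all
simple, the surface $\{uv=p(z)\}$ has a negative definite form of rank $d-1$.
It has the automorphisms $(ue^{h(z)},ve^{-h(z)},z)$ for all $h\in\O(\C)$.
\item {\em The dimension matters.} The fourfold $\{uv=x^5+y^5+z^5-1\}$ has, up
to sign, the intersection form of $Q$. So it has at least eight positive and
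eight negative directions. The same formula gives an infinite-dimensional group
of automorphisms.
\item {\em Stein cannot be replaced by K\"ahler and holomorphically convex.}
Remove a fibre from a minimal elliptic surface over $\P_1$ with a section. The
result has $b^+=2p_g$, which can be arbitrarily large, and an
infinite-dimensional group of fibrewise translations.
\item {\em Finiteness assumptions are needed in $(ii)$ and $(iii)$.} In
\S\ref{s-curves} we meet Stein surfaces $\{(z,\zeta):e^\zeta=P(z)\}$ with
$b^+=\infty$ and the automorphism $\zeta\mapsto\zeta-2\pi i$ of infinite order.
After deleting the curves $\zeta=2\pi ik$, $k\in\N$, we still have a Stein
surface with $b^+=\infty$, and this map becomes an injective self-map which is
not onto.
\end{enumerate}

\section{Preparations}

Let $X$ be a complex manifold of dimension $n$. A holomorphic section $\sigma$
of $K_X^m$, locally $\sigma=s\,(dz_1\wedge\dots\wedge dz_n)^m$, defines the
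density
\[
|\sigma|^{2/m}=|s|^{2/m}\prod_j i\,dz_j\wedge d\bar z_j .
\]
Let $A_m(X)$ be the vector space of those $\sigma$ for which
$\int_X|\sigma|^{2/m}<\infty$. Thus $A_1(X)$ is the Hilbert space of
square-integrable holomorphic $n$-forms. H\"older's inequality gives
\begin{equation}\label{prod}
A_k(X)\cdot A_l(X)\subset A_{k+l}(X).
\end{equation}
As $|s|^{2/m}$ is plurisubharmonic, a bound for $\int_X|\sigma|^{2/m}$ gives
locally uniform bounds for $\sigma$.

\begin{definition}
We say that $X$ is {\em of general type} if there are $m$ and
$\sigma_0,\ldots,\sigma_n\in A_m(X)$ such that
$\sigma_1/\sigma_0,\ldots,\sigma_n/\sigma_0$ are local coordinates at some
point where $\sigma_0\neq0$.
\end{definition}

\begin{lemma}\label{project}
Let $M$ be an oriented Riemannian manifold of dimension $2k$. For a closed real
$k$-form $\alpha$ with compact support, let $h_\alpha$ be its projection onto
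the orthogonal complement in $L^2$ of $\{d\gamma:\gamma\text{ smooth with
compact support}\}$. Then $h_\alpha$ is smooth, closed and coclosed. For every
other such form $\alpha'$ and every smooth closed $k$-form $\eta\in L^2$ we have
\[
\int h_\alpha\wedge\eta=\int\alpha\wedge\eta,\qquad
\int h_\alpha\wedge h_{\alpha'}=\int\alpha\wedge\alpha' .
\]
\end{lemma}

\begin{proof}
We have $h_\alpha=\lim(\alpha+d\gamma_j)$ in $L^2$. So $h_\alpha$ is weakly
closed. It is weakly coclosed by definition, and hence smooth. The first
identity follows from Stokes' theorem by passing to the limit. Applying it
twice gives the second.
\end{proof}

\begin{lemma}\label{cubic}
Let $Y$ be an open Riemann surface with $A_1(Y)\neq\{0\}$. Then
$\dim A_3(Y)\ge2$.
\end{lemma}

\begin{proof}
Suppose that the genus is at least two, possibly infinite. There are four
closed real $1$-forms with compact support and invertible intersection matrix.
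By lemma~\ref{project} their projections $h_j$ are linearly independent. Hence
the forms $h_j+i*h_j\in A_1(Y)$ are linearly independent over $\R$, and
$A_1(Y)$ contains two $\C$-linearly independent elements $\alpha,\alpha'$. Take
$\alpha^3$ and $\alpha^2\alpha'$.

A Riemann surface of finite genus is a domain in a compact one of the same
genus \cite{Bo}. In genus one we may thus assume
$Y\subset(\C/\Lambda)\setminus\{0\}$, and we take $dz^3$ and $\wp(z)\,dz^3$.
Double poles are allowed because $|z|^{-4/3}$ is locally integrable.

In genus zero $\P_1\setminus Y$ is infinite, since square-integrable
holomorphic forms extend across isolated points. Choose distinct
$a_1,\ldots,a_4\in\C\setminus Y$ and take $z^j\prod_l(z-a_l)^{-2}\,dz^3$ for
$j=0,1$.
\end{proof}

\begin{lemma}\label{across}
Let $X$ be a Stein manifold and $Z\subsetneq X$ a closed analytic subset. If
holomorphic maps $f_j:X\to X$ converge locally uniformly on $X\setminus Z$,
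then they converge locally uniformly on $X$ to a holomorphic map $X\to X$.
\end{lemma}

\begin{proof}
Embed the target as a closed submanifold of some $\C^N$. Each point of $Z$ is
the centre of a closed coordinate polydisc $\bar\Delta^{n-1}\times\bar\Delta$
such that $\bar\Delta^{n-1}\times\partial\Delta$ misses $Z$. Apply the maximum
principle to $f_j-f_k$ in the last variable.
\end{proof}

\section{Positive classes}\label{s-hodge}

Let $X$ be a Stein surface. Holomorphic $2$-forms on $X$ are closed, and
integration over $c\in H_2(X,\R)$ is a continuous functional on $A_1(X)$. We
define $\omega_c\in A_1(X)$ by
\[
\int_c\omega=\langle\omega,\omega_c\rangle=\int_X\omega\wedge\bar\omega_c
\qquad\forall\,\omega\in A_1(X).
\]
The map $c\mapsto\omega_c$ is $\R$-linear.

\begin{proposition}\label{hodge}
For all $c\in H_2(X,\R)$ we have $2\|\omega_c\|^2\ge c\cdot c$. In particular
$2\dim_\C A_1(X)\ge b^+(X)$.
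\end{proposition}

\begin{proof}
A closed embedding into $\C^N$ gives $X$ a complete K\"ahler metric of infinite
volume, with K\"ahler form $\kappa$. Assume $c\cdot c>0$, and let $\alpha$ be a
closed real form with compact support which is Poincar\'e dual to $c$. Write
$h_\alpha=h^++h^-$ with $*h^\pm=\pm h^\pm$. Both summands are closed, coclosed
and square-integrable. By lemma~\ref{project},
\begin{equation}\label{sd}
\|h^+\|^2-\|h^-\|^2=c\cdot c,\qquad \int\alpha\wedge h^+=\|h^+\|^2 .
\end{equation}
Being real and self-dual, $h^+$ has the form $\sigma+\bar\sigma+u\kappa$ with
$\sigma$ of type $(2,0)$ and $u$ a real function. The Laplacian preserves types
and commutes with multiplication by $\kappa$. So $u$ is a square-integrable
harmonic function.

For cut-off functions $\chi$, integration by parts gives
$\int\chi^2|du|^2\le4\int u^2|d\chi|^2$. By completeness $u$ is constant, and
$u=0$ because the volume is infinite. Now the $(2,1)$-part of $dh^+=0$ reads
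$\bar\partial\sigma=0$. Thus $\sigma\in A_1(X)$. Since
$\|h^+\|^2=2\|\sigma\|^2$, \eqref{sd} yields $2\|\sigma\|^2\ge c\cdot c$ and
$\Re\int_c\sigma=\|\sigma\|^2$. Therefore $\|\omega_c\|\ge\|\sigma\|$, which
proves the inequality. It follows that $c\mapsto\omega_c$ is injective on every
positive definite subspace.
\end{proof}

\section{From two forms to local coordinates}\label{s-coord}

The quotient of two elements of $A_1(X)$ is one meromorphic function. We find a
second function on one of its fibres, using that the fibres are not compact.
To extend it we use the theorem of Ohsawa and Takegoshi.

\begin{theorem}[\cite{OT}]\label{ot}
There is an absolute constant $C_0$ with the following property. Let $W$ be a
Stein surface, $\psi$ a plurisubharmonic function on $W$, and $f\in\O(W)$ with
$df\neq0$ at all points of $Y=f^{-1}(0)$. For every holomorphic $1$-form
$\gamma$ on $Y$ with $\int_Ye^{-\psi}|\gamma|^2<\infty$ there is a holomorphic
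$2$-form $\Gamma$ on $W$ with $\Gamma=\gamma\wedge df$ along $Y$ and
\[
\int_W\frac{e^{-\psi}|\Gamma|^2}{(1+|f|^2)^2}\le C_0\int_Ye^{-\psi}|\gamma|^2 .
\]
\end{theorem}

\begin{proposition}\label{gen-type}
A Stein surface $X$ with $\dim A_1(X)\ge2$ is of general type. In particular
this holds if $b^+(X)\ge3$.
\end{proposition}

\begin{proof}
{\em Choice of a fibre.} Let $\omega_0,\omega_1\in A_1(X)$ be linearly
independent. The manifold $M=\{\omega_0\neq0\}$ is Stein, and
$f=\omega_1/\omega_0$ is a non-constant holomorphic function on $M$. On each
regular fibre of $f$ the equation $\omega_0=\alpha\wedge df$ defines a
holomorphic $1$-form $\alpha$ without zeros. By the theorems of Sard and
Fubini, $\alpha$ is square-integrable on some non-empty regular fibre $Y$, which
may be disconnected. Subtracting a multiple of $\omega_0$ from $\omega_1$, we
may assume $Y=f^{-1}(0)$.

Let $Y_0$ be a component of $Y$. It is not compact, since $M$ is Stein. By
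lemma~\ref{cubic} there is $q\in A_3(Y_0)$ such that $q/\alpha^3$ is not
constant. Define $u\in\O(Y)$ by $u=q/\alpha^3$ on $Y_0$ and $u=1$ elsewhere.
Then $u$ has isolated zeros, and
\[
0<I=\int_Y|u|^{2/3}|\alpha|^2<\infty .
\]

{\em Extension.} Put $\nu=(1+|f|^2)^{-2}|\omega_0|^2$. We claim that $u$ has an
extension $h\in\O(M)$ with
\begin{equation}\label{ext}
\int_M|h|^{2/3}\nu\le2C_0I .
\end{equation}
Let $h_0\in\O(M)$ be any extension, and let $W\Subset M$ be a connected Stein
open set which meets $Y$. Suppose that $h_k\in\O(W)$ extends $u|_{Y\cap W}$.
Apply theorem~\ref{ot} with $\gamma=u\alpha$ and $\psi=\frac43\log|h_k|$. We
obtain an extension $h_{k+1}=\Gamma/\omega_0$ with
\[
\int_W|h_{k+1}|^2|h_k|^{-4/3}\nu\le C_0I .
\]
Let $J_k=\int_W|h_k|^{2/3}\nu$. Then $J_0<\infty$, and H\"older's inequality
gives
\[
J_{k+1}=\int_W\bigl(|h_{k+1}|^2|h_k|^{-4/3}\bigr)^{1/3}
\bigl(|h_k|^{2/3}\bigr)^{2/3}\nu\le(C_0I)^{1/3}J_k^{2/3}.
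\]
Hence $J_k\le2C_0I$ for large $k$. Now let $W$ exhaust $M$. The extensions so
obtained are locally uniformly bounded. The limit of a subsequence satisfies
\eqref{ext} by Fatou's lemma.

{\em Integrability.} By H\"older's inequality again,
\[
\int_M|h\omega_0^9|^{2/9}\le\Bigl(\int_M|h|^{2/3}\nu\Bigr)^{1/3}
\Bigl(\int_M|\omega_0|^2+|\omega_1|^2\Bigr)^{2/3}<\infty .
\]
Near a smooth point of the reduced curve $X\setminus M$, choose coordinates in
which this curve is $\{z_1=0\}$, and write $h\omega_0^9=s\,(dz_1\wedge dz_2)^9$.
The mean value inequality on bidiscs whose first radius is $|z_1|/2$ gives
$|s|^{2/9}=O(|z_1|^{-2})$, that is, $s=O(|z_1|^{-9})$. So $h\omega_0^{18}$ is
bounded there. It therefore extends holomorphically across the smooth points of
$X\setminus M$, and then across the isolated singular points.

By \eqref{prod}, the sections $\omega_0^{18}$, $f\omega_0^{18}$ and
$h\omega_0^{18}$ belong to $A_{18}(X)$. The functions $f,h$ are local
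coordinates at every point of $Y_0$ where $du\ne0$. The last assertion follows
from proposition~\ref{hodge}.
\end{proof}

\section{Proper actions}\label{s-proper}

In this section $X$ is a Stein manifold of general type, of any dimension, and
$m$ is as in the definition. Put
\[
N=\sup\Bigl\{|\sigma|^{2/m}:\sigma\in A_m(X),\ \int_X|\sigma|^{2/m}\le1\Bigr\}.
\]
As the supremum of a locally bounded equicontinuous family, $N$ is a continuous
density. It is positive outside a proper analytic subset. Let $H$ be the space
of holomorphic sections of $K_X^m$ with
\[
\|\sigma\|_H^2=\int_X\bigl(|\sigma|^{2/m}/N\bigr)^mN<\infty .
\]
Since $N$ is locally bounded, this norm dominates the local $L^2$ norms. So $H$
is a Hilbert space, and convergence in $H$ implies locally uniform convergence.
If $\int|\sigma|^{2/m}\le1$, then the integrand above is at most
$|\sigma|^{2/m}$. Hence $A_m(X)\subset H$.

For an orthonormal basis $(e_j)$ of $H$ let
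\[
B=\sum_j|e_j|^2=\sup\{|\sigma|^2:\|\sigma\|_H\le1\}.
\]
On $\{B>0\}$ we have the smooth form $\beta=i\partial\bar\partial\log B$,
computed in any local holomorphic frame. Let $X_0$ be the set of points at
which $H$ generates the $1$-jets of $K_X^m$. Its complement is the common zero
set of a family of Wronskians, and it is a proper analytic subset because $X$
is of general type. Choosing the basis such that at most one member is non-zero
at a given point, we see that
\[
X_0=\{x\in X:B(x)>0\text{ and }\beta(x)>0\}.
\]
The group $\Aut(X)$ preserves $N$ and acts unitarily on $H$. Thus it preserves
$B$, $\beta$ and $X_0$.

For $x\in X_0$ let $k_x\in H$ be a unit vector orthogonal to the sections which
vanish at $x$. It is unique up to a factor of modulus one.

\begin{lemma}\label{kernels}
If $K\subset X$ is compact, then $\{k_x:x\in K\cap X_0\}$ is relatively compact
in $H$.
\end{lemma}

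\begin{proof}
It suffices to consider a neighbourhood of a point $p\in X$. The sheaf of ideals
generated by $H$ is coherent. On a small coordinate ball $V$ around $p$ it is
generated by finitely many unit vectors $s_1,\ldots,s_r\in H$, which we regard
as functions. By Cartan's theorem B every $\sigma\in H$ can be written as
$\sum a_is_i$ with $a_i\in\O(V)$.

Fix a smaller ball $V'\Subset V$ around $p$. The pairs
$(\sigma,a)\in H\oplus(L^2\cap\O)(V')^r$ with $\sigma=\sum a_is_i$ on $V'$ form
a Hilbert space which projects onto $H$. So we may choose $a=a(\sigma)$ as a
bounded linear function of $\sigma$. The functionals
$\ell_i(x):\sigma\mapsto a_i(\sigma)(x)$ depend continuously on $x\in V'$ in the
norm of $H^*$. Evaluation at $x$ is
\[
\operatorname{ev}_x=\sum_i s_i(x)\ell_i(x),\qquad\text{and}\qquad
|s_i(x)|\le\|\operatorname{ev}_x\| .
\]
Hence, for $x\in X_0$ in a compact subset of $V'$, the functionals
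$\operatorname{ev}_x/\|\operatorname{ev}_x\|$ lie in a compact subset of $H^*$.
Up to factors of modulus one, they are represented by the $k_x$.
\end{proof}

\begin{proposition}\label{proper}
With the compact-open topology, $G=\Aut(X)$ is a Lie group with countably many
components, and it acts properly on $X$.
\end{proposition}

\begin{proof}
The isometry group of a connected Riemannian manifold, complete or not, is a
second countable Lie group acting properly. These are the theorems of van
Dantzig--van der Waerden and Myers--Steenrod, see \cite[I.4 and VI.3]{KN}. We
apply them to $(X_0,\beta)$. If $g_j\in G$ converge to an isometry of $X_0$,
then the $g_j^{-1}$ converge to its inverse. By lemma~\ref{across} both
sequences converge on $X$, and their limits are mutually inverse automorphisms.
So $G$ embeds as a closed topological subgroup of the isometry group. It is
therefore a Lie group which acts properly on $X_0$.

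For $\sigma,\tau\in H$, the integrals defining their norms are concentrated on
a compact subset of $X_0$, up to an arbitrarily small error. By properness on
$X_0$ it follows that
\begin{equation}\label{mixing}
\langle g^*\tau,\sigma\rangle_H\to0\quad\text{as }g\to\infty\text{ in }G.
\end{equation}
Suppose that the action on $X$ is not proper. Then there are $g_j\to\infty$ and
points $x_j$ such that $x_j$ and $y_j=g_j(x_j)$ stay in a compact subset of $X$.
After a small perturbation we may assume $x_j\in X_0$. By lemma~\ref{kernels}
we may also assume that $k_{x_j}\to\sigma$ and $k_{y_j}\to\tau$ in $H$. But
$g_j^*k_{y_j}$ equals $k_{x_j}$ up to a factor of modulus one. Hence
$|\langle g_j^*\tau,\sigma\rangle_H|\to1$, contradicting \eqref{mixing}.
\end{proof}

\begin{proposition}\label{recur}
Let $f:X\to X$ be an injective holomorphic map with $f^*|\omega|^2=|\omega|^2$
for some $\omega\in A_1(X)\setminus\{0\}$. Then $f$ is an automorphism.
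\end{proposition}

\begin{proof}
The measure $\mu=|\omega|^2$ is finite and has the same null sets as Lebesgue
measure. We have $\mu(f(E))=\mu(E)$ for Borel sets $E$. So $f(X)$ has full
measure and $f$ is measure preserving.

Pull-back by $f$ does not increase $\int|\sigma|^{2/m}$. Therefore $f^*N\le N$,
and the function $v=N/\mu$ satisfies $v\circ f\le v$ almost everywhere. Since
$v\circ f$ and $v$ have the same distribution, they agree almost everywhere. By
continuity $f^*N=N$. It follows that $f^*$ does not increase the norm of $H$,
whence $f^*B\le B$. The same argument, applied to $B^{1/m}/\mu$, gives
$f^*B=B$. Consequently $f$ maps $X_0$ into itself and preserves $\beta$.

Now $f$ acts on the bundle of unitary frames of $(X_0,\beta)$. It preserves the
finite measure given by $\mu$ and the Haar measure on the fibres. By
Poincar\'e's recurrence theorem there are a frame $e$ and integers $k_j\ge1$
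with $f^{k_j}_*e\to e$.

Let $\Omega\subset X_0$ be the set of points at which the $1$-jets of $f^{k_j}$
converge to that of the identity. It is not empty. Local isometries commute
with the exponential map. Hence every point of $X_0$ has a neighbourhood $V$
such that $f^{k_j}\to\operatorname{id}$ uniformly on $V$ as soon as $V$ meets
$\Omega$. Thus $\Omega$ is open and closed in $X_0$, and
$f^{k_j}\to\operatorname{id}$ locally uniformly on $X_0$. By
lemma~\ref{across} this holds on $X$. So each point of $X$ lies in
$f^{k_j}(X)\subset f(X)$ for large $j$.
\end{proof}

\section{The case $b^+\ge3$}

We use Heinzner's complexification theorem \cite{He} in the following special
case. If $S^1$ acts continuously by automorphisms on a Stein manifold $X$, then
$X$ embeds equivariantly as an open subset in a Stein manifold $X^\C$ with a
holomorphic $\C^*$-action.

\begin{proof}[Proof of theorem~\ref{main}]
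By propositions~\ref{gen-type} and~\ref{proper}, $G=\Aut(X)$ is a Lie group
with countably many components which acts properly. Fix $c\in H_2(X,\R)$ with
$c\cdot c>0$, represented by a cycle with compact support $K$.

$(i)$ If $g$ lies in the identity component $G^0$, then
$g_*c\cdot c=c\cdot c\neq0$, so $g(K)\cap K\ne\emptyset$. By properness $G^0$
is compact. This holds for every Stein surface with $b^+\ge3$.

If $G^0$ is not trivial, it contains a circle group. The corresponding Stein
surface $X^\C$ contains $X$, so $b^+(X^\C)\ge3$ and $\Aut(X^\C)^0$ is compact.
Thus all $\C^*$-orbits in $X^\C$ are relatively compact. By Liouville's theorem
they are points, which is absurd. Hence $G$ is discrete and countable.

$(ii)$ If $G$ is infinite, proper discontinuity gives infinitely many pairwise
disjoint translates of $K$. The corresponding translates of $c$ are pairwise
orthogonal and have positive square. So $b^+(X)=\infty$.

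$(iii)$ Let $f:X\to X$ be injective and holomorphic. Then $f^*$ is an operator
of norm at most one on $A_1(X)$. Its adjoint $T$ satisfies
$T\omega_a=\omega_{f_*a}$ for all $a\in H_2(X,\R)$. So $T$ preserves the complex
span $E$ of the $\omega_a$, which is finite-dimensional.

As $f$ is an orientation preserving open embedding, $f_*$ preserves the
intersection form. Proposition~\ref{hodge} gives
\[
2\|T^k\omega_c\|^2\ge f^k_*c\cdot f^k_*c=c\cdot c>0\qquad\forall k\in\N .
\]
Hence there are $\omega\in E\setminus\{0\}$ and $\lambda\in\C$ with
$|\lambda|=1$ and $T\omega=\lambda\omega$. Now
$\langle f^*\omega,\omega\rangle=\bar\lambda\|\omega\|^2$ and
$\|f^*\omega\|\le\|\omega\|$ force $f^*\omega=\bar\lambda\omega$.
Proposition~\ref{recur} shows that $f$ is an automorphism.
\end{proof}

\begin{proof}[Proof of corollary~\ref{no-tame}]
We repeat the diagonal argument of \cite[\S4]{W1}. List the automorphisms as
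$(\phi_k)_{k\in\N}$, with repetitions allowed. For an infinite discrete set
$\{x_k:k\in\N\}$ put $\zeta(x_k)=\rho(\phi_k(x_k))+1$. Then no automorphism
$\phi$ satisfies $\rho\circ\phi\ge\zeta$ on this set.
\end{proof}

\section{The case $\C^2\setminus C$}\label{s-curves}

Let $C$ and $U$ be as in theorem~\ref{curves}, and let $P$ be a reduced defining
function of $C$. The Stein surface
\[
X=\{(z,\zeta)\in\C^2\times\C:e^\zeta=P(z)\}
\]
is an infinite cyclic covering of $\C^2\setminus C$, with deck transformation
$t:\zeta\mapsto\zeta+2\pi i$.

\begin{proposition}\label{cover}
We have $b^+(X)=\infty$.
\end{proposition}

\begin{proof}
It suffices to find one class of positive square, since any cycle has
infinitely many pairwise disjoint translates.

{\em Two chains.} Choose oriented simple closed curves $a,b$ in the regular part
of $C\cap U$ which meet in exactly one point, transversally. For a small
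neighbourhood $\Sigma$ of $a\cup b$ in $C$ there is a smooth tubular
neighbourhood $\Sigma\times\{|w|<\epsilon\}\subset U$ on which $P=w$. Thus the
preimage $X_U\subset X$ of $U\setminus C$ contains
$\Sigma\times\{\Re\zeta<\log\epsilon\}$.

Since $C\cap U$ is irreducible, $H_1(U\setminus C,\Z)\simeq\Z$ is generated by a
meridian, and $X_U$ is connected. With real coefficients, the exact sequence
\[
H_1(X_U)\xrightarrow{t-1}H_1(X_U)\to H_1(U\setminus C)\to H_0(X_U)\to0
\]
of the covering \cite{Mi} shows that $t-1$ is surjective. The bounded
semianalytic set $U\setminus C$ has the homotopy type of a finite complex. So
$H_1(X_U)$ is a Noetherian $\R[t,t^{-1}]$-module, and $t-1$ is also injective.
The classes of $a\times\{\zeta\}$ and $b\times\{\zeta\}$ do not depend on
$\zeta$. They are therefore $t$-invariant, and hence zero.

Fix a real $\zeta_0<\log\epsilon$ and real $2$-chains bounded by
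$a\times\{\zeta_0\}$ and $b\times\{\zeta_0\}$. Multiplying $P$ by a large
positive constant translates $\zeta$. So we may assume that $\epsilon>2$ and
that both chains lie in $\{\Re\zeta>0\}$. Put $p=-1+\pi i$ and $q=-2$. Adding
cylinders over paths in the $\zeta$-plane, we get chains $A$ and $B$ with
\[
\partial A=a\times\{p\},\qquad\partial B=b\times\{q\},
\]
which in $\{\Re\zeta<0\}$ coincide with $a\times[\pi i,p]$ and $b\times[0,q]$,
suitably oriented.

{\em Two cycles.} For $k\ge1$ consider the cycles
\begin{align*}
c_k&=t^kA-A+a\times[p,p+2\pi ik],\\
c'_k&=\sum_{j=1}^k\Bigl(t^{j+k}B-t^jB+b\times[q+2\pi ij,q+2\pi i(j+k)]\Bigr),
\end{align*}
where the vertical cylinders are oriented so that the boundaries cancel. The
vertical cylinder of $c_k$ meets each of $tB,\ldots,t^kB$ transversally in one
point, always with the same sign. It misses the rest of $c'_k$, and the
vertical cylinders of $c'_k$ miss $c_k$. The intersection numbers $A\cdot t^jB$
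are defined, since neither chain meets the boundary of the other, and they
vanish for large $|j|$. Hence
\[
|c_k\cdot c'_k|=k+O(1).
\]

Next take a compactly supported isotopy of $\Sigma$ which moves $a$ off itself.
Apply it on the slices $\Sigma\times\{w\}$, cut off as a function of $|w|$
between $|w|=1$ and $|w|=2$, and lift it to $X$. This gives a diffeomorphism
$\theta$ which is isotopic to the identity, preserves $\zeta$ and commutes with
$t$. The cycles $c_k$ and $\theta c_k$ do not meet in $\{\Re\zeta<0\}$. So
$c_k\cdot c_k$ is a signed sum of four of the numbers $A\cdot t^j\theta A$,
which vanish for large $|j|$. Thus $c_k\cdot c_k=O(1)$. The same argument with
$b$ gives $c'_k\cdot c'_k=O(k)$.

The Gram determinant of $c_k,c'_k$ is therefore $-k^2+O(k)$. For large $k$ it
is negative, and the span of $c_k,c'_k$ contains a class of positive square.
\end{proof}

\begin{proof}[Proof of theorem~\ref{curves}]
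Since $C$ is irreducible, $X$ is the maximal abelian covering of
$\C^2\setminus C$. So every automorphism of $\C^2\setminus C$ lifts to $X$. Let
$K\subset\C^2\setminus C$ be compact, and choose a compact set
$\tilde K\subset X$ which maps onto $K$. An automorphism $g$ with
$g(K)\cap K\ne\emptyset$ has a lift $\tilde g$ with
$\tilde g(\tilde K)\cap\tilde K\neq\emptyset$. By proposition~\ref{cover} and
theorem~\ref{main} there are only finitely many such $\tilde g$. Thus the
action is properly discontinuous. In particular the group is countable, and the
proof of corollary~\ref{no-tame} applies.
\end{proof}

\section{Some open questions}

\begin{itemize}
\item Does theorem~\ref{main} hold for $b^+=1$ and $b^+=2$? The proof goes
through unless $A_1(X)$ is one-dimensional, apart from the exclusion of circle
actions, which uses the same condition on $X^\C$. The complement of an ample
curve in a K3 surface shows that $\dim A_1(X)=1$ does occur.
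\item Is it enough in theorem~\ref{curves} that $C$ is irreducible and of
positive genus?
\item Is the order of $\Aut(X)$ bounded as $X$ ranges over all Stein structures
on a fixed oriented smooth $4$-manifold with $3\le b^+<\infty$?
\end{itemize}

\end{document}
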